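\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\calA}{\mathcal A}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Exponential sums with arbitrary signs]
{On the $L^1$ norm of exponential sums over primes with arbitrary signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

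\begin{document}

\begin{abstract}
Let $(a_p)$ be arbitrary complex numbers of modulus one, indexed by the primes.
We show that
\[
\int_0^1\Bigl|\sum_{p\le X}a_pe^{2\pi ip\alpha}\Bigr|\,d\alpha=X^{1/2+o(1)},
\]
uniformly in the coefficients. The previous lower bound had exponent $1/4$.
The proof applies to bounded coefficients on any set sifted by a sieve of
positive dimension.
\end{abstract}

\maketitle

\section{Introduction}

Put $e(t)=e^{2\pi it}$ and $\T=\R/\Z$. Given an integer $X\ge2$ and complex
numbers $a_n$ with $|a_n|\le1$, let
\[
 S(\alpha)=\sum_{1\le n\le X}a_ne(n\alpha),\qquad
 V=\|S\|_2^2=\sum_{n\le X}|a_n|^2 .
\]
Then $\max|a_n|\le\|S\|_1\le V^{1/2}\le X^{1/2}$. One would like to know which
arithmetic properties of the coefficients force $\|S\|_1=X^{1/2-o(1)}$.

For the Liouville function $\lambda$, Pandey and Radziwi\l\l~\cite{PR} obtained
the lower bound $X^{1/4-o(1)}$, and Li, Sun and Wang~\cite{LSW} sharpened it to
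$\gg X^{1/4}$. Krause, Li, Sun and Wang~\cite{KLSW} reached $X^{1/3-o(1)}$ for
infinitely many $X$. For other multiplicative functions, see \cite{BK} and the
references there.

Balog and Ruzsa~\cite{BR} found that the support of the coefficients can by
itself force a power lower bound. For sums over primes, Vaughan~\cite{Vaughan}
had proved that $\|\sum_{n\le X}\Lambda(n)e(n\alpha)\|_1\gg X^{1/2}$. Eckels,
Jin, Ledoan and Tobin~\cite[(26) and (28)]{EJLT} showed that every sequence
supported on the primes satisfies
\begin{equation}\label{eq:EJLT}
 \|S\|_1\gg\frac{1}{X^{1/2}\log X}\sup_\alpha
 \Bigl|\sum_{p\le X}\Bigl(1-\frac pX\Bigr)a_pe(p\alpha)\Bigr|,
 \qquad
 \|S\|_1\gg\frac{V^{1/2}}{X^{1/4}(\log X)^{1/2}} .
\end{equation}
The first bound gives the exponent $1/2$ only if there is a frequency with no
power cancellation. For general signs, \eqref{eq:EJLT} gives the exponent
$1/4$. We obtain the optimal exponent for every choice of signs.

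\begin{theorem}\label{thm:primes}
Let $\delta>0$, let $I$ be a set of $X$ consecutive positive integers, and let
$|a_p|\le1$ for the primes $p\in I$. Then
\[
 \int_\T\Bigl|\sum_{p\in I}a_pe(p\alpha)\Bigr|\,d\alpha
 \gg_\delta X^{-1/2-\delta}\sum_{p\in I}|a_p|^2 .
\]
In particular, if $|a_p|=1$ for all $p\le X$, then
\[
 X^{1/2-\delta}\ll_\delta\int_\T\Bigl|\sum_{p\le X}a_pe(p\alpha)\Bigr|\,d\alpha
 \le X^{1/2}.
\]
\end{theorem}

For random signs the last assertion follows from Khintchine's inequality. The
theorem says that no choice of signs improves on a random one by a power of
$X$. For example, the norm is $X^{1/2+o(1)}$ when $a_p=\lambda(p+1)$, when $a_p$
is the normalized Hecke eigenvalue of a fixed holomorphic newform, and when
$a_p=\chi(p)$ for any character of modulus $X^{O(1)}$.

\begin{remark}
We use the vanishing of the coefficients on residue classes, and no
multiplicativity. Our results therefore do not cover $a_n=\lambda(n)$ on all
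integers. We also do not prove the stronger inequality
$\|S\|_1\gg_\delta X^{-\delta}\|S\|_2$ for sparse sets of primes.
\end{remark}

Theorem~\ref{thm:primes} comes from a statement about sifted sequences. Fix a
set $\calP$ of primes such that, for some $d>0$,
\begin{equation}\label{eq:mertens}
 \sum_{p\le y,\ p\in\calP}\frac{\log p}{p}=d\log y+O(1)\qquad(y\ge2).
\end{equation}

\noindent\textbf{Hypothesis \boldmath$\calS(\eta)$.}
For every $p\in\calP$ with $\exp(\sqrt{\log X})<p\le X^\eta$ there is a residue
$r_p$ such that $a_n=0$ whenever $n\equiv r_p\pmod p$.

\begin{theorem}\label{thm:main}
Let $\eta,\delta>0$, and let $X$ be sufficiently large in terms of
$\calP,\eta,\delta$. If $|a_n|\le1$ and $\calS(\eta)$ holds, then
\begin{equation}\label{eq:main}
 \int_{\{|S|\le X^{1/2+\delta}\}}|S(\alpha)|^2\,d\alpha\ge X^{-\delta}V .
\end{equation}
Consequently $\int_\T|S|^s\ge X^{s/2-1-3\delta}V$ for $0<s\le2$.
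\end{theorem}

The proof starts from the identity behind the arithmetic large sieve
\cite{Montgomery}. For each prime in $\calS(\eta)$,
\begin{equation}\label{eq:identity}
 S(\alpha)=-\sum_{c=1}^{p-1}e(-cr_p/p)\,S(\alpha+c/p).
\end{equation}
Suppose, as a model, that $|S|$ equals $h$ on a set $E$ of very small measure
and vanishes elsewhere. By \eqref{eq:identity}, each $\alpha\in E$ has a
neighbour $\alpha+c/p\in E$ for each $p$. Since $E$ is small, a large sieve
inequality shows that it typically has few such neighbours. Iterating
\eqref{eq:identity} with large primes, we write $S(\alpha)$ as a weighted
average of about $X^{1/2}$ values $S(\alpha+b)$, where the fractions $b$ have
denominators up to $X^{1/2}$.

These fractions depend on $\alpha$. The main step is to show that a single
collection of fractions serves for about $X^{1/2}$ well-spaced points $\alpha$.
We reach these points by applying \eqref{eq:identity} with much smaller primes,
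and we show by an entropy argument that such a move hardly changes the
collection. Two applications of the classical large sieve then give
$X^{1/2}h^2\le X^{3/2+o(1)}$, that is, $h\le X^{1/2+o(1)}$.

In general a large value of $S$ may be cancelled in \eqref{eq:identity} by many
smaller ones. We handle this with a norm that lies slightly below the $\ell^1$
norm. The size of the small primes is selected by means of a divergent series,
as in Tao's entropy decrement argument~\cite{Tao}. The common collection of
fractions is found by conditioning on random samples, a device due to
Montanari~\cite{Montanari} and to Raghavendra and Tan~\cite{RT}.

Section~\ref{sec:tools} contains the large sieve inequalities and the norm.
Sections~\ref{sec:small} and~\ref{sec:large} treat the small and the large
primes. Section~\ref{sec:proof} produces the well-spaced points and completes
the proofs.

\subsection*{AI assistance}
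This paper, including its proofs, was produced by Claude (Anthropic).

\section{Large sieve inequalities and an auxiliary norm}\label{sec:tools}

We may assume that $\delta<1/10$. Put $\eps=\min(\delta,\eta)/100$. From now on
$X$ is large, and implied constants may depend on $\calP,\eta,\delta$.

\begin{lemma}[{\cite[Theorem~1]{MV}}]\label{lem:classical}
If $\alpha_1,\alpha_2,\ldots$ are $1/X$-separated points of $\T$, then the
matrix $(e(n\alpha_r))_{n\le X,\,r}$ and its transpose have operator norm at
most $\sqrt{2X}$.
\end{lemma}

Let $1\le N\le\sqrt{\log X}$. A \emph{block of width $1/N$} is a set
$\calP\cap(y,yX^{1/N}]$ with $2\le y\le X^{1-1/N}$. We give it the probability
distribution $\rho$ proportional to $(\log p)/p$. By \eqref{eq:mertens},
\begin{equation}\label{eq:rho}
 \rho(p)\ll\frac{N\log p}{p\log X}.
\end{equation}
The symbol $\E_\rho$ denotes an average over primes drawn independently from
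specified blocks. Write
\[
 \Sigma_mg(\alpha)=\sum_{c\bmod m}g(\alpha+c/m).
\]
A step function on $\T$ is \emph{regular} if its jumps lie at rationals with
denominators at most $X^{12}$. The next lemma rests on the same divisor count
as Gallagher's larger sieve~\cite{Gallagher}.

\begin{lemma}\label{lem:step}
Let $m$ be a product of $r$ primes, one from each of $r$ disjoint blocks of
width $1/N$, and suppose that always $m\le m_0\le X$. Put
$\calA g=\E_\rho\Sigma_mg$. There is a constant $C_0$, depending only on
$\calP$, such that every regular $g$ satisfies
\[
 \|\calA g\|_2\le(C_0N)^r\|g\|_2+m_0\|g\|_1 .
\]
\end{lemma}

\begin{proof}
The operator $\calA$ multiplies $\widehat g(n)$ by
$\E_\rho[m\one_{m\mid n}]\le m_0$. Thus $n=0$ contributes at most $m_0\|g\|_1$.
For $0<|n|\le X^{60}$ the multiplier is a product of $r$ sums
$\sum_{p\mid n}p\rho(p)$, each of which is $O(N)$ by \eqref{eq:rho}. The steps
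of $g$ have length at least $X^{-24}$, so $g$ has total variation at most
$2X^{24}\|g\|_2$. Hence $|\widehat g(n)|\le X^{24}\|g\|_2/|n|$, and the
frequencies $|n|>X^{60}$ contribute at most $\|g\|_2$.
\end{proof}

Let $0<\kappa,\theta<1/4$, and put
\[
 \psi(u)=\kappa u+\theta\log(1+u)\qquad(u\ge0).
\]
For a nonzero vector $x=(x_c)_{c\bmod q}$ with nonnegative entries, define
\begin{equation}\label{eq:norm}
 \calN(x)=\max_\mu\,\exp\sum_c\mu_c\bigl(\log x_c+\ell_c-\psi(\ell_c)\bigr),
 \qquad \ell_c=\log\frac1{\mu_c}.
\end{equation}
Here $\mu$ runs over the probability vectors carried by the support of $x$, and
terms with $\mu_c=0$ are omitted. Set $\calN(0)=0$. Then $\calN$ is symmetric,
homogeneous and increasing in each coordinate. The second derivative of
$\mu_c(\ell_c-\psi(\ell_c))$ with respect to $\mu_c$ is
$-(1-\psi'(\ell_c)+\psi''(\ell_c))/\mu_c<0$, so the maximizer is unique. We
write $D(\pi\|\pi')=\sum_b\pi(b)\log(\pi(b)/\pi'(b))$.

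\begin{lemma}\label{lem:norm}
Let $\mu$ be the maximizer for $x$.
\begin{enumerate}
\item[(i)] We have $\max_cx_c\le\calN(x)\le\sum_cx_c$ and
\[
 \calN(x)\ge(1+\log q)^{-\theta}\Bigl(\sum_cx_c^{1/(1-\kappa)}\Bigr)^{1-\kappa}.
\]
\item[(ii)] Let $\pi_c$ be probability distributions on a finite set, and put
$\bar\pi=\sum_c\mu_c\pi_c$. Draw $c$ from $\mu$ and then $b$ from $\pi_c$. If
$z^b$ are nonnegative vectors with $z^b_c>0$ almost surely, then
\[
 \E\log\frac{\calN(z^b)}{\bar\pi(b)\calN(x)}
 \ge\E\log\frac{z^b_c}{\pi_c(b)x_c}
 +\E\bigl[\psi'(\ell_c)D(\pi_c\|\bar\pi)\bigr].
\]
\item[(iii)] For every nonnegative vector $y$ we have
$\sum_c\mu_cy_c/x_c\le\calN(y)/\calN(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The upper bound is Jensen's inequality. For the lower bounds, test
\eqref{eq:norm} with a point mass and with the vector proportional to
$x_c^{1/(1-\kappa)}$. In the second case use
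$\sum_c\mu_c\log(1+\ell_c)\le\log(1+\log q)$, which holds for every probability
vector.

(ii) Test $\calN(z^b)$ with the vector $\mu_c\pi_c(b)/\bar\pi(b)$. This replaces
$\ell_c$ by $\ell_c^b=\ell_c-\log(\pi_c(b)/\bar\pi(b))\ge0$. Average over $b$
and subtract the formula for $\log\calN(x)$. We obtain the claimed inequality
with $\E[\psi(\ell_c)-\psi(\ell_c^b)]$ as its last term. It remains to note
that $\psi(\ell_c)-\psi(\ell_c^b)\ge\psi'(\ell_c)(\ell_c-\ell_c^b)$ by
concavity.

(iii) Taking $z^b_c=\pi_c(b)x_c$ in (ii) and using Jensen's inequality, we see
that $\calN$ is subadditive. For $s>0$ it follows that
\[
 \calN(x)+s\calN(y)\ge\calN(x+sy)\ge\calN(x)\prod_c(1+sy_c/x_c)^{\mu_c}.
\]
Compare the derivatives at $s=0$.
\end{proof}

\section{Small primes and the choice of scale}\label{sec:small}

Until the end of the proof of Theorem~\ref{thm:main}, we suppose that
\eqref{eq:main} fails. Put $h=X^{1/2+\delta}$. Then $|S|$ exceeds $h$ somewhere,
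and so $V\ge1$, because $|S|\le\sqrt{XV}$.

Cut $\T$ at the multiples of $X^{-10}$. On each of the resulting arcs, let $W$
be the supremum of $|S|$. Thus $|S|\le W\le|S|+X^{-7}$. Write
\[
 w=W\one_{W\ge h},\qquad v=W\one_{W<h}.
\]
Our assumption and the bound $\|w\|_1\le\|w\|_2^2/h$ give
\begin{equation}\label{eq:basic}
 V\le\|W\|_2^2\le2V,\qquad \|v\|_2^2\le2X^{-\delta}V,\qquad
 \|W\|_1\le2X^{-\delta/2}V^{1/2}.
\end{equation}
Also $|S|\ge0.9w$ everywhere.

For an integer $j$ with
\begin{equation}\label{eq:jrange}
 (\log\log X)^{100}\le j\le(\log X)^{1/10},
\end{equation}
put
\[
 Q=X^{\eps/j},\qquad \kappa=\frac{300\log j}{\eps\log Q},\qquad
 \theta=\frac1{100\log\log X}.
\]
Both $\kappa$ and $\theta$ are $o(1)$. Divide $\calP\cap(Q^{1-\eps},Q]$ into
blocks $J_1,\ldots,J_j$ of width $\eps^2/j^2$. These primes are covered by
$\calS(\eta)$. For these blocks we have $C_0N\le j^3$ and $\rho(q)\le j^3/q$.

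Given $\mathbf q=(q_1,\ldots,q_j)$ with $q_k\in J_k$, let
$M=q_1\cdots q_j\le X^\eps$, and let $G_k$ be the subgroup of $\T$ of order
$q_1\cdots q_k$. For a function $g\ge0$ on $\T$, define
\[
 g_0=g,\qquad
 g_k(\alpha)=\calN\bigl((g_{k-1}(\alpha+c/q_k))_{c\bmod q_k}\bigr).
\]
The function $g_k$ is $G_k$-periodic, and $g\le g_j\le\Sigma_Mg$. The
construction commutes with translations.

\begin{lemma}\label{lem:growth}
There is a $j$ satisfying \eqref{eq:jrange} for which
\[
 Z:=\E_\rho\bigl[M^{-1}\|w_j\|_2^2\bigr]\ge e^{3j/5}V .
\]
\end{lemma}

\begin{proof}
Let $j_0=\lceil(\log\log X)^{100}\rceil$ and
$j_{k+1}=\lceil1000j_k\log j_k\rceil$, and keep the terms that satisfy
\eqref{eq:jrange}. Since $\log j_{k+1}-\log j_k\le2\log\log j_k$,
\[
 \sum_{k\ge1}\frac1{\log j_k}\ge
 \int_{\log j_1}^{(\log\log X)/10}\frac{dy}{2y\log y}\longrightarrow\infty
 \qquad(X\to\infty).
\]
Let $u_k$ be the largest number with $\int_{W<u_k}W^2\le j_k^{-7j_k}V$. The
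$u_k$ are nonincreasing, and $h\le u_k\le X$ by \eqref{eq:basic}. Hence some
$k\ge1$ satisfies
\[
 \log\frac{u_{k-1}}{u_k}\le\frac{\eps^2\log X}{30000\log j_k}.
\]
Take $j=j_k$, so that $(u_{k-1}/u_k)^\kappa\le e^{j/100}$. Put
\[
 f^-=W\one_{W<u_k},\qquad f^+=W-f^-,\qquad f=W\one_{u_k\le W\le u_{k-1}}.
\]
By the maximality of $u_{k-1}$,
\[
 \|f\|_2^2\ge\bigl(j_{k-1}^{-7j_{k-1}}-j^{-7j}\bigr)V\ge e^{-j/100}V .
\]

Draw $\alpha$ with density proportional to $f^2$, and draw $\mathbf q$
independently from $\rho$. By Lemma~\ref{lem:step} and \eqref{eq:basic}, the
mean of $\Sigma_Mf^-(\alpha)/W(\alpha)$ is at most
\[
 \bigl(j^{3j}\|f^-\|_2+X^\eps\|W\|_1\bigr)/\|f\|_2=o(1).
\]
The identity \eqref{eq:identity} gives $\Sigma_q|S|\ge2|S|$ for each prime
$q\mid M$, and hence $\Sigma_MW\ge2^j|S|$. Therefore
\begin{equation}\label{eq:doubling}
 \Sigma_Mf^+(\alpha)\ge2^{j-1}W(\alpha)
\end{equation}
with probability at least $1/2$.

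The nonzero values of $f^+$ are at least $u_k$, and $f^+\le w$. Applying
Lemma~\ref{lem:norm}(i) $j$ times, we find that
\[
 w_j\ge e^{-j/100}\bigl(\Sigma_M(w^{1/(1-\kappa)})\bigr)^{1-\kappa}
 \ge e^{-j/100}u_k^\kappa(\Sigma_Mf^+)^{1-\kappa}.
\]
Together with \eqref{eq:doubling}, this yields
\[
 Z\ge e^{-j/50}u_k^{2\kappa}\,\E_\rho\int_\T f^+(\Sigma_Mf^+)^{1-2\kappa}
 \ge\tfrac12e^{-j/25}2^{(j-1)(1-2\kappa)}\|f\|_2^2 .
\]
The lemma follows, since $\log2-1/20>3/5$.
\end{proof}

Fix this $j$. The nonzero values of $w_j$ lie in $[h,X^2]$. We may therefore
choose $H\ge h$ such that the function
\[
 U=w_j\one_{H\le w_j<X^\eps H}
\]
satisfies
\begin{equation}\label{eq:Zprime}
 Z':=\E_\rho\bigl[M^{-1}\|U\|_2^2\bigr]\ge\eps Z/2\ge e^{j/2}\|w\|_2^2 .
\end{equation}

We now define a random pair $(\mathbf q,\alpha)$. From here on, $\PP$ and $\E$
refer to its law. Write $\alpha_k=\alpha+G_k$. The maximizer in the definition
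of $w_k(\alpha)$ is a distribution on the $q_k$ cosets of $G_{k-1}$ inside
$\alpha_k$. We call these cosets the \emph{children} of $\alpha_k$. Let
$\mu_k=e^{-\ell_k}$ be the mass of the child $\alpha_{k-1}$, and let $\mu_k^*$
be the largest mass of a child. (If $w_k(\alpha)=0$, use the uniform
distribution.) Give $(\mathbf q,\alpha)$ the probability density
\begin{equation}\label{eq:law}
 U(\alpha)^2\mu_1\cdots\mu_j/Z'
\end{equation}
with respect to $\rho(q_1)\cdots\rho(q_j)\,d\alpha$. In other words, we first
choose $(\mathbf q,\alpha_j)$ with weight $U^2/M$, and then pass repeatedly to
a random child. With
\[
 Y_k=(q_1,\ldots,q_k,\alpha_k),
\]
the sequence $Y_j,Y_{j-1},\ldots,Y_0=\alpha$ is a Markov chain. Iterating
\eqref{eq:norm} and Lemma~\ref{lem:norm}(iii) along the chain gives
\begin{align}
 \E\log\frac{w_j(\alpha)}{w(\alpha)}&=\sum_{k=1}^j\E[\ell_k-\psi(\ell_k)],
 \label{eq:gibbs}\\
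 \E\Bigl[\frac{g(\alpha)}{w(\alpha)}\Bigm|Y_j\Bigr]
 &\le\frac{g_j(\alpha)}{w_j(\alpha)}\qquad(g\ge0).\label{eq:support}
\end{align}

Let $i$ be uniform on $\{1,\ldots,j\}$ and independent of $(\mathbf q,\alpha)$.
Put
\[
 \Delta_k=\frac{\PP(q_k\mid Y_{k-1})}{\rho(q_k)},\qquad \gamma=\E[1-\mu_i^*].
\]
The next lemma says that the descent often branches, and that the branching is
spread over many primes.

\begin{lemma}\label{lem:branch}
We have $\gamma\ge1/(10\log j)$ and $\PP(\Delta_i>Q^\eps)\le\gamma/100$.
\end{lemma}

\begin{proof}
Consider the relative entropy of \eqref{eq:law} with respect to the density
$w(\alpha)^2/\|w\|_2^2$. By \eqref{eq:gibbs} it equals
\[
 \sum_k\E[\ell_k-2\psi(\ell_k)]-\log(Z'/\|w\|_2^2).
\]
By the chain rule, in the order $\alpha,q_1,\ldots,q_j$, and by convexity, it is
at least $\sum_k\E\log\Delta_k$. Thus \eqref{eq:Zprime} gives
\begin{equation}\label{eq:excess}
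 \E[\ell_i-\log\Delta_i]\ge\tfrac12+2\kappa\,\E\ell_i .
\end{equation}

We next prove that
\begin{equation}\label{eq:moment}
 \E\bigl[(e^{\ell_i}/\Delta_i)^{1/2}\bigr]\le j^2 .
\end{equation}
Condition on $i$ and $q_1,\ldots,q_{i-1}$. Let $\sigma$ be the density of
$\alpha_{i-1}$, viewed as a $G_{i-1}$-periodic probability density on $\T$. Let
$\rho(q)\sigma_q$ be the joint density of $(q_i,\alpha_{i-1})$. Then
$\Delta_i=\sigma_q/\sigma$ and $e^{\ell_i}=(\Sigma_q\sigma_q)/\sigma_q$ when
$q_i=q$. By the periodicity of $\Sigma_q\sigma_q$ and the Cauchy--Schwarz
inequality, the conditional expectation is at most
\[
 \sum_{q\in J_i}\rho(q)\int_\T\sqrt{\Sigma_q\sigma_q}\,\sqrt\sigma
 =\sum_{q\in J_i}\frac{\rho(q)}q\int_\T\sqrt{\Sigma_q\sigma_q}\;\Sigma_q\sqrt\sigma
 \le\langle\calA\sqrt\sigma,\sqrt\sigma\rangle^{1/2},
\]
where $\calA$ is the operator of Lemma~\ref{lem:step} for the block $J_i$. The
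function $\sqrt\sigma$ is regular. It is supported on $\{w>0\}+G_{i-1}$, which
has measure at most $2X^{\eps-2\delta}$. Hence $Q\|\sqrt\sigma\|_1\le1$, and
Lemma~\ref{lem:step} gives $\|\calA\sqrt\sigma\|_2\le j^3+1$. This proves
\eqref{eq:moment}.

Select one child of $\alpha_i$ of mass $\mu_i^*$, and let $F$ be the event that
$\alpha_{i-1}$ is this child. Then $\PP(F)=1-\gamma$. As $\E\Delta_i^{-1}\le1$,
\[
 \E[\one_F\ell_i]=\E\Bigl[\mu_i^*\log\frac1{\mu_i^*}\Bigr]\le\gamma,\qquad
 \E[-\one_F\log\Delta_i]\le\E[\one_F(\Delta_i^{-1}-1)]\le\gamma .
\]
On the complement of $F$ we use Jensen's inequality and \eqref{eq:moment}. Then
\eqref{eq:excess} implies that
\[
 \tfrac12+2\kappa\,\E\ell_i\le2\gamma+2\gamma\log(j^2/\gamma).
\]
The right side increases with $\gamma$, and it is less than $5\gamma\log j$ when
$\gamma\ge1/(10\log j)$. It follows that $\gamma\ge1/(10\log j)$ and
$\E\ell_i\le\gamma\eps(\log Q)/120$. Finally
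$\E(\log\Delta_i)_+\le\E\ell_i+1$, by \eqref{eq:excess} and
$\E\Delta_i^{-1}\le1$. Markov's inequality gives the second assertion.
\end{proof}

\section{Large primes and trees of fractions}\label{sec:large}

Let $L=\lceil1/\eps\rceil$. Divide $\calP\cap(X^{(1-\eps)/(2L)},X^{1/(2L)}]$
into blocks $J'_1,\ldots,J'_L$ of width $\eps/(2L^2)$. These primes are also
covered by $\calS(\eta)$. A \emph{path of length $l$}, where $0\le l\le L$, is a
point
\[
 b=\frac{c_1}{p_1}+\cdots+\frac{c_l}{p_l}\in\T,\qquad
 p_k\in J'_k,\quad 1\le c_k<p_k .
\]
This representation is unique. We write $|b|=l$, and call the partial sums,
including $0$ and $b$, the \emph{prefixes} of $b$. Put
\[
 \rho(b)=\prod_{k\le l}\rho(p_k),\qquad
 \xi(b)=\prod_{k\le l}\bigl(-e(-c_kr_{p_k}/p_k)\bigr).
\]
A \emph{tree} is a nonempty set $T$ of paths that is closed under taking
prefixes. Its weight is $\rho(T)=\sum_{b\in T}\rho(b)$. Let $T^+$ consist of the
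paths in $T$ and their one-step extensions, and define
\[
 S_T(\alpha)=\sum_{b\in T,\ |b|=L}\xi(b)\rho(b)S(\alpha+b).
\]
Apply \eqref{eq:identity}, averaged over the next block, at each $b\in T$ with
$|b|<L$. This gives
\begin{equation}\label{eq:boundary}
 S(\alpha)=S_T(\alpha)+\sum_{b\in T^+\setminus T}\xi(b)\rho(b)S(\alpha+b).
\end{equation}

For $B\ge1$ and $g\ge0$, define the maximal function
\[
 \calT_Bg(\alpha)=\max_{\rho(T)\le B}\ \sum_{b\in T^+}\rho(b)g(\alpha+b).
\]
When a maximizing tree is needed, we take the first one in a fixed ordering. Put
\[
 B_0=X^{2\eps}H/h,\qquad B^*=X^{2\eps}B_0 .
\]

\begin{lemma}\label{lem:maximal}
For $1\le B\le X^\eps B_0$, with all functions evaluated at $\alpha$,
\[
 \E\frac{\calT_Bw}{w}\le\E\frac{\calT_{B^*}w_j}{w_j}\ll1,\qquad
 \E\frac{\calT_Bv}{w}\ll X^{-\delta/3}.
\]
\end{lemma}

\begin{proof}
Let $g$ be $w$ or $v$. The union of the maximizing trees for $\calT_Bg$ at the
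$M$ points of $\alpha_j$ is a tree of weight at most $B^*$. Apply
\eqref{eq:support} to the translates of $g$ by its paths and their one-step
extensions. We obtain
\begin{equation}\label{eq:transfer}
 \E\frac{\calT_Bg}{w}\le\E\frac{\calT_{B^*}g_j}{w_j}
 =\frac1{Z'}\,\E_\rho\Bigl[M^{-1}\int_\T U\,\calT_{B^*}g_j\Bigr].
\end{equation}

Fix $\mathbf q$, let $T_x$ be the maximizing tree for $\calT_{B^*}g_j(x)$, and
put
\[
 U^{(l)}(x)=\sum_{|b|=l}\rho(b)\,U(x-b)\one_{b\in T_{x-b}} .
\]
These functions are regular, since their jumps have denominators at most
$X^{11}M$. Let $\calA_l$ be the operator of Lemma~\ref{lem:step} for $J'_l$.
Then $U^{(0)}=U$, $U^{(l)}\le\calA_lU^{(l-1)}$, and
\[
 \int_\T U\,\calT_{B^*}g_j\le\langle U,g_j\rangle
 +\sum_{l=1}^L\langle\calA_lU^{(l-1)},g_j\rangle .
\]
We have $\|U\|_1\le\|U\|_2^2/H$ and $\|U\|_2\le M\|w\|_2\le2X^{1/2+\eps}$.
Therefore
\[
 X^\eps\|U^{(l)}\|_1\le X^\eps B^*\|U\|_1\le2X^{6\eps-\delta}\|U\|_2\le\|U\|_2 .
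\]
Lemma~\ref{lem:step} and induction on $l$ now give
$\|\calA_lU^{(l-1)}\|_2\ll\|U\|_2$. Thus the integral in \eqref{eq:transfer} is
$O(\|U\|_2\|g_j\|_2)$. By the Cauchy--Schwarz inequality, \eqref{eq:transfer} is
\[
 \ll\bigl(\E_\rho[M^{-1}\|g_j\|_2^2]/Z'\bigr)^{1/2}.
\]
For $g=w$ this is $O(1)$ by \eqref{eq:Zprime}. For $g=v$ use
$\|v_j\|_2\le M\|v\|_2$, \eqref{eq:basic} and $Z'\ge V$.
\end{proof}

Put $\tau=j^{-1/100}$, so that $\tau=o(\gamma)$. Apply Lemma~\ref{lem:maximal}
and the pigeonhole principle to the values $B_0X^{k\tau}$ with
$0\le k\le\eps/\tau$. We find $B\ge B_0$ and $B'=X^\tau B\le X^\eps B_0$ such
that
\begin{equation}\label{eq:stable}
 \E\frac{\calT_{B'}w-\calT_Bw}{w}\ll\tau .
\end{equation}
Let $T(\alpha)$ be the maximizing tree for $\calT_Bw(\alpha)$. Given
$(i,\mathbf q,\alpha)$, draw a path $b$ from the distribution
\[
 \pi_0(b)=\frac{\rho(b)w(\alpha+b)}{\calT_Bw(\alpha)}\one_{b\in T(\alpha)^+},
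\]
which depends only on $\alpha$. Let $\pi_k$ be the conditional law of $b$ given
$Y_k$, and put $D_k=D(\pi_{k-1}\|\pi_k)$. We show that a typical step of the
descent has little effect on this law.

\begin{lemma}\label{lem:info}
We have
\[
 \sum_{k=1}^j\E D_k\ll\frac{\log X}j,\qquad
 \E\frac{D_i}{1+\ell_i}\ll\tau^{99}.
\]
\end{lemma}

\begin{proof}
Put
\[
 \Phi_k=\E\log\frac{\rho(b)w_k(\alpha+b)}{\pi_k(b)w_k(\alpha)}.
\]
Then $\Phi_0=\E\log(\calT_Bw/w)\ge0$. Given $Y_j$, the path $b$ lies in $T^+$ for
a fixed tree $T$ of weight at most $B^*$. Hence Jensen's inequality and
Lemma~\ref{lem:maximal} give $\Phi_j\le\log\E(\calT_{B^*}w_j/w_j)\ll1$.

Condition on $Y_k$, and apply Lemma~\ref{lem:norm}(ii) with
\[
 x_c=w_{k-1}(\beta+c/q_k),\qquad z^b_c=\rho(b)w_{k-1}(\beta+c/q_k+b),
\]
where $\beta$ is a fixed point of $\alpha_k$. By the Markov property, $\pi_k$ is
the average of $\pi_{k-1}$ over the random child. We obtain
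$\Phi_k-\Phi_{k-1}\ge\E[\psi'(\ell_k)D_k]$. Summing over $k$ gives
\[
 \sum_{k=1}^j\E\Bigl[\Bigl(\kappa+\frac\theta{1+\ell_k}\Bigr)D_k\Bigr]\ll1 .
\]
Both assertions follow, because $1/\kappa\le(\log X)/j$ and
$1/\theta\le100/\tau$.
\end{proof}

Let $t=\lceil\tau^{-4}\rceil$. Given all the previous random variables, draw
$b_1,\ldots,b_t$ independently from $\pi_{i-1}$. Put
\[
 C=(i,q_1,\ldots,q_{i-1},b_1,\ldots,b_t).
\]

\begin{proposition}\label{prop:tree}
There is a tree $T_C$, depending only on $C$ and of weight at most $B'$, such
that
\begin{equation}\label{eq:large}
 |S_{T_C}(\alpha)|\ge\tfrac12X^{-2\eps}H
\end{equation}
with probability $1-O(\tau)$.
\end{proposition}

\begin{proof}
Let $\nu$ be the conditional law of $b$ given $C$. Fix $i$ and
$q_1,\ldots,q_{i-1}$ for the moment. The distribution $\Pi=\pi_{i-1}$ is a
regular step function of $\alpha$, so it takes at most $X^{24}$ values. Given
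$\Pi$, the paths $b_1,\ldots,b_t$ and $b_{t+1}=b$ are independent and
identically distributed. The mutual informations
$I(\Pi;b_{k+1}\mid b_1,\ldots,b_k)$ are therefore nonincreasing in $k$, and
their sum is at most $24\log X$. The last of them is the mean of
$\log(\pi_{i-1}(b)/\nu(b))$. Combining this with Lemma~\ref{lem:info}, we get
\begin{equation}\label{eq:pinning}
 \E\log\frac{\pi_0(b)}{\nu(b)}\le\sum_{k=1}^j\E D_k+\frac{24\log X}{t}
 \ll\tau^4\log X .
\end{equation}

Write $\nu[b']$ and $\pi_0[b']$ for the masses of the set of paths with prefix
$b'$. Let $T_C$ consist of the paths all of whose prefixes $b'$ satisfy
\[
 \nu[b']\ge X^{-\tau/2}\rho(b')/B .
\]
This is a tree of weight at most $(L+1)X^{\tau/2}B$. In particular,
$T_C\cup T(\alpha)$ has weight at most $B'$. We claim that
\begin{equation}\label{eq:covered}
 \PP(b\notin T_C)\ll\tau^3 .
\end{equation}

For $0\le l\le L$, let $b^{(l)}$ be $b$ truncated to at most $l$ steps, and let
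$R_l=\PP(b^{(l)}\mid\alpha)/\PP(b^{(l)}\mid C)$. The data processing inequality
and \eqref{eq:pinning} give $\E\log R_l\ll\tau^4\log X$. Also
$\E R_l^{-1}\le1$. Hence, with probability $1-O(\tau^3)$, every prefix $b'$ of
$b$ satisfies $\nu[b']\ge X^{-\tau/4}\pi_0[b']$.

Since $\rho(T(\alpha))\le B$, the probability that $b$ has a prefix
$b'\in T(\alpha)$ with $\pi_0[b']<X^{-\tau/4}\rho(b')/B$ is at most
$X^{-\tau/4}$. The only prefix that can lie outside $T(\alpha)$ is $b$ itself.
For this prefix we have $w(\alpha+b)\ge h$, and so $\pi_0[b]\ge\rho(b)/B$ unless
\[
 \calT_Bw(\alpha)>hB\ge X^{2\eps}H\ge X^\eps w(\alpha).
\]
By Lemma~\ref{lem:maximal}, the last event has probability $O(X^{-\eps})$. This
proves \eqref{eq:covered}.

Now separate the paths of $T_C^+\setminus T_C$ according to whether they lie in
$T(\alpha)^+$. Since $W=v+w$,
\[
 \sum_{b'\in T_C^+\setminus T_C}\rho(b')W(\alpha+b')
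 \le\calT_{B'}v+(\calT_{B'}w-\calT_Bw)+\calT_Bw\sum_{b'\notin T_C}\pi_0(b').
\]
Apply Markov's inequality, using Lemma~\ref{lem:maximal}, \eqref{eq:stable} and
\eqref{eq:covered}. With probability $1-O(\tau)$, each of the first two terms is
at most $w(\alpha)/9$, while $\calT_Bw\le w(\alpha)/\tau$ and the last sum is at
most $\tau^2$. In that case \eqref{eq:boundary} gives
\[
 |S_{T_C}(\alpha)|\ge0.9w(\alpha)-w(\alpha)/3\ge w(\alpha)/2 .
\]
Finally, \eqref{eq:support} with $g=1$ gives $\E[1/w(\alpha)]\le X^\eps/H$. Thus
$w(\alpha)\ge X^{-2\eps}H$ with probability at least $1-X^{-\eps}$.
\end{proof}

\section{Well-spaced large values and the proofs of the theorems}\label{sec:proof}

\begin{proposition}\label{prop:points}
For some value of $C$, the inequality \eqref{eq:large} holds on a
$1/X$-separated set of at least $X^{1/2-3\eps}$ points of $\T$.
\end{proposition}

\begin{proof}
We first show that the descent still branches after conditioning on $C$. Put
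\[
 R=\prod_{k=1}^t\frac{\pi_{i-1}(b_k)}{\pi_i(b_k)} .
\]
Condition on $i$, $Y_i$ and $Y_{i-1}$. The logarithm of each factor has mean
$D_i$. Its negative part has mean at most
$\sum_{b'}(\pi_i(b')-\pi_{i-1}(b'))_+$, which is at most $\sqrt{D_i}$ by
Pinsker's inequality. By Lemma~\ref{lem:info} and the Cauchy--Schwarz
inequality,
\[
 \E\frac{(\log R)_+}{1+\ell_i}\le t\,\E\frac{D_i+\sqrt{D_i}}{1+\ell_i}\ll\tau^2 .
\]
Hence $R\le(e/\mu_i)^\tau$ with probability $1-O(\tau)$.

Let $\widetilde\mu=\PP(\alpha_{i-1}\mid Y_i,C)$. Given $i$ and $Y_i$, each
tuple $(b_1,\ldots,b_t)$ admits at most one child with $\widetilde\mu>1/2$. The
joint probability of the tuple and this child is $\mu_iR\prod_k\pi_i(b_k)$. Sum
over the tuples for which $R\le(e/\mu_i)^\tau$, and use $x^{1-\tau}\le x+\tau$.
This gives
\[
 \PP(\widetilde\mu>1/2)\le e^\tau\,\E\bigl[(\mu_i^*)^{1-\tau}\bigr]+O(\tau)
 \le1-\gamma+O(\tau).
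\]

Let $\alpha'_{i-1}$ be a conditionally independent copy of $\alpha_{i-1}$ given
$(Y_i,C)$. The two cosets differ with probability
$\E[1-\widetilde\mu]\ge\gamma/2-O(\tau)$. Call the pair \emph{good} if the
cosets differ, each contains a point satisfying \eqref{eq:large}, and each has
$\Delta_i\le Q^\eps$. By Lemma~\ref{lem:branch} and Proposition~\ref{prop:tree},
the pair is good with probability at least $\gamma/4$.

Both cosets lie in one coset of the finite group generated by $G_{i-1}$ and the
fractions $1/q$ with $q\in J_i$. Fix $C$ and this larger coset so that the
conditional probability of a good pair is at least $\gamma/4$. We obtain a
finite graph whose vertices are cosets $x$ of $G_{i-1}$. Its edges are the good
pairs, weighted symmetrically by their conditional probabilities. Write $P(x)$
for the conditional probability that $\alpha_{i-1}=x$, and discard the vertices
with $P(x)=0$.

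Repeatedly delete any vertex $x$ whose remaining outgoing weight is less than
$\gamma P(x)/10$. The total weight lost is at most $\gamma/5$, so a nonempty
graph remains. The samples $b_1,\ldots,b_t$ are conditionally independent of
$q_i$ given $Y_{i-1}$. Hence the edges from $x$ that use a given prime $q$ have
total weight at most
\[
 Q^\eps\rho(q)P(x)\le j^3Q^{2\eps-1}P(x).
\]
Each remaining vertex $x$ therefore has a remaining neighbour $x+c/q$, with
$q\nmid c$, for at least $2Q^{1-3\eps}$ primes $q\in J_i$.

Put $r=\lfloor(1-\eps)j/(2\eps)\rfloor$, so that $X^\eps Q^{2r}\le X$. Starting
from a fixed remaining vertex, consider the walks of length $r$ that use
distinct primes. The number of different sets of primes that occur is at least
\[
 Q^{(1-3\eps)r}/r!\ge X^{1/2-3\eps}.
\]
For each such set choose one walk, and choose a point satisfying
\eqref{eq:large} in its final coset. The difference of two chosen points is a
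rational with denominator at most $X^\eps Q^{2r}\le X$. It is nonzero in $\T$,
because some prime occurs in exactly one of the two walks. Thus the points are
$1/X$-separated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T=T_C$ be the tree in Proposition~\ref{prop:points}. We have
\[
 S_T(\alpha)=\sum_{n\le X}a_n\phi(n)e(n\alpha),\qquad
 \phi(n)=\sum_{b\in T,\ |b|=L}\xi(b)\rho(b)e(nb).
\]
The paths of length $L$ have denominators at most $X^{1/2}$, so they are
$1/X$-separated. By \eqref{eq:rho} they satisfy $\rho(b)\ll X^{-(1-\eps)/2}$.
Moreover $\rho(T)\le B'\le X^{3\eps}H/h$. Apply Lemma~\ref{lem:classical} first
to the points of Proposition~\ref{prop:points} and then to these paths. Since
$|a_n|\le1$, we obtain
\[
 \tfrac14X^{1/2-7\eps}H^2\le2X\sum_{n\le X}|\phi(n)|^2
 \le4X^2\sum_{b\in T,\ |b|=L}\rho(b)^2\ll X^{3/2+4\eps}H/h .
\]
Consequently
\[
 X^{1+2\delta}=h^2\le Hh\ll X^{1+11\eps}.
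\]
This is impossible for large $X$, so \eqref{eq:main} holds. The last assertion
of the theorem follows because $|S|^s\ge h^{s-2}|S|^2$ wherever $|S|\le h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
By scaling, we may assume that $\max|a_p|=1$. The integral is then at least $1$,
so we may also assume that $X$ is large and $\sum|a_p|^2\ge2X^{1/2}$. The primes
exceeding $X^{1/2}$ now carry at least half of this sum. Restricting to them
amounts to convolution with the exponential sum over an interval of at most $X$
integers, and so increases the $L^1$ norm by at most a factor $O(\log X)$. After
translation to $[1,X]$, the restricted sequence satisfies $\calS(1/2)$ with
$\calP$ the set of all primes. The first assertion follows from
Theorem~\ref{thm:main} with $s=1$ and with $\delta/4$ in place of $\delta$. The
second follows from the first and Chebyshev's bound $\pi(X)\gg X/\log X$.
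\end{proof}

\end{document}
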